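\documentclass[12pt,letterpaper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}
\newcommand{\sJ}{\mathsf J}
\newcommand{\sP}{\mathsf P}
\newcommand{\sS}{\mathsf S}
\newcommand{\I}{\mathrm i}
\newcommand{\e}{\mathrm e}
\newcommand{\de}{\mathrm d}
\newcommand{\del}{\partial}
\newcommand{\delbar}{\overline\partial}
\newcommand{\zbar}{{\bar z}}
\newcommand{\eps}{\varepsilon}
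\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Det}{Det}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\SL}{SL}

\begin{document}

\title[A Lee--Yang theorem for Hitchin's equations]{A Lee--Yang Theorem for Hitchin's Equations and the Hitchin Metric at All Radii}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(E,\varphi)$ be a stable Higgs bundle of rank $n$, possibly parabolic. We prove that the harmonic metrics of the ray $(E,t\varphi)$ continue holomorphically to the sector $|\arg t|<\pi/2n$, with positive real part. This angle is optimal. On a compact surface the full Hitchin--Simpson theorem remains true for every complex $t$ in the sector.

It follows that along every ray in the moduli space the hyperk\"ahler $L^2$ metric is the integral of an explicit kernel against a positive measure, and that the energy is a complete Bernstein function of $t^{2n}$. One power series, with a universal error bound, computes the metric at all radii from its germ at any one radius. When $E$ is stable, a series built from the Narasimhan--Seshadri metric converges to the solution of Hitchin's equations for all $t$.
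\end{abstract}

\maketitle

\section{Introduction}

The hyperk\"ahler metric on the moduli space $\cM$ of Higgs bundles \cite{Hit87} is defined through the solutions of a nonlinear elliptic system, and describing it effectively is a long-standing problem. The usual approach is to follow a ray $(E,t\varphi)$ and study the pullback $g_t$ of the metric as a function of the radius $t$. Much is now known at the two ends of such a ray. In this paper we find an exact analytic structure which holds along the whole of every ray, in every rank, and which ties the two ends together.

At large radius the guiding picture is that of Gaiotto, Moore and Neitzke \cite{GMN10,GMN13}, in which $g_t$ is a semiflat metric plus exponentially small corrections. After the work of Mazzeo, Swoboda, Weiss and Witt \cite{MSWW} and of Dumas and Neitzke \cite{DN}, exponential decay was proved by Fredrickson \cite{Fre} and, for all smooth spectral curves, by Mochizuki \cite{Moc23}. Fredrickson, Mazzeo, Swoboda and Weiss \cite{FMSW} treated parabolic Higgs bundles of rank two and obtained the optimal rate on the four-punctured sphere. Other four-dimensional cases are treated by Cao \cite{Cao}. These results concern large $t$ and rays which avoid the discriminant. At the other end one has the local construction of Feix and Kaledin \cite{Feix,Kal} near the moduli space of stable bundles, and the expansions of Heller, Heller and Meneses \cite{HHM} on punctured spheres, which converge for small weights and small Higgs fields.

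In between, the implicit function theorem shows that $g_t$ is real analytic in $t$. It does not locate the complex singularities, so it does not say how far any expansion can be used. Such singularities do occur. For the closely related thermodynamic Bethe ansatz they were explored numerically by Dorey and Tateo \cite{DT}. What is needed is an analogue of the Lee--Yang theorem \cite{LY}, that is, a region free of singularities which does not depend on the system.

We show that such a region exists and find the largest one among sectors. Consider the equation
\[
F_h^\perp+t^2[\varphi,\varphi^{*_h}]=0
\]
in rank $n$, with $t$ complex and $h$ a sesquilinear form which need not be Hermitian. Suppose that $|\arg t|<\pi/2n$. On a compact surface we prove that there is a solution satisfying a natural pointwise positivity condition if and only if $(E,\varphi)$ is polystable, and that it is unique in the stable case (Theorem \ref{thm:main}). The solutions depend holomorphically on $t$, and the same continuation exists for parabolic Higgs bundles. The angle cannot be increased, for any $n\ge2$ and any curve of genus at least two (Proposition \ref{prop:sharp}).

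Positivity in the sector has strong consequences for real $t$. At every point of $\cM$, including those over the discriminant, the metric satisfies
\[
g_t=\int_0^1\frac{\de\Gamma(y)}{y\,t^{2n-2}+(1-y)\,t^{-2n}}
\]
for a positive measure $\Gamma$ with values in Hermitian forms (Theorem \ref{thm:metric}). The germ of $g_t$ at any one radius, for instance one in the semiflat regime, then gives $g_t$ on the entire ray by a single power series whose error bound depends only on $n$. The energy $\|t\varphi\|^2_{L^2}$, which up to a constant is Hitchin's K\"ahler potential, is a complete Bernstein function of $t^{2n}$ (Theorem \ref{thm:energy}). Its classical monotonicity is thus the first of an infinite sequence of inequalities. When $E$ is a stable bundle, perturbation theory around the Narasimhan--Seshadri metric converges for \emph{all} $t$ after an explicit change of variable (Corollary \ref{cor:NS}). These statements are complementary to the Gaiotto--Moore--Neitzke integral equation, which we neither use nor prove.

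Complexified Hitchin equations have been studied by El Emam and Sagman \cite{ES}, who also complexify the conformal structure. Their solutions lie near the real locus, or on and near a locus of opers. For non-Hermitian $h$ the convexity behind the usual existence proofs is lost, and we proceed differently. The phases of $h$ obey a maximum principle which confines them to a permutohedron, provided $n|\arg t^2|<\pi$. We split the equation into its curvature part and its Higgs part, in the manner of the Trotter formula, and show that each part defines a holomorphic map preserving this confinement. The resulting iteration converges for real $t$, and Vitali's theorem does the rest. The curvature step is the matrix Szeg\H o construction of Wiener and Masani \cite{WM}, whose link with Yang--Mills theory is explained in \cite{CS,Don}. The Higgs step is constructed using Rad\'o's theorem.

\S\ref{sec:background} collects background on harmonic metrics and on phases of matrices. The two steps of the iteration are constructed in \S\ref{sec:blocks}. They are assembled into approximate solutions in \S\ref{sec:approx}, and we pass to exact solutions in \S\ref{sec:exact}. The results on the moduli space are in \S\ref{sec:geometry}. The examples in \S\ref{sec:examples} prove optimality and return to the setting of \cite{FMSW}. Each theorem is stated precisely in the section where it is proved.

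\section{Background}\label{sec:background}

Let $(E,\varphi)$ be a Higgs bundle of rank $n\geq2$ on a connected Riemann surface $X$. We reserve the letter $C$ for a compact surface. Fix a Hermitian metric on $\Det E$; all metrics on $E$ are required to induce it. Throughout,
\[
s=t^2,\qquad \Sigma=\{s\in\C^\times:\ |\arg s|<\pi/n\}.
\]

\subsection{Hitchin's equations with complex coupling}
A \emph{complex metric} is a smooth nondegenerate sesquilinear form $h$ on $E$. In a holomorphic frame and coordinate write $h(u,v)=v^\dagger Hu$ and $\varphi=f\,\de z$. The formulas $F_h=\delbar(H^{-1}\del H)$ and $\varphi^{*_h}=H^{-1}f^\dagger H\,\de\zbar$ are independent of the frame whether or not $H$ is Hermitian. We study
\begin{equation}\label{eq:hitchin}
F_h^\perp+s[\varphi,\varphi^{*_h}]=0,
\end{equation}
where $\perp$ denotes the trace-free part. In local computations we always divide $H$ by the positive function $(\det H)^{1/n}$. Then $\det H=1$, and \eqref{eq:hitchin} reads
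\begin{equation}\label{eq:local}
R(H):=\del_\zbar(H^{-1}\del_zH)=s[f,f^*],\qquad f^*=H^{-1}f^\dagger H .
\end{equation}
For $s>0$, a positive definite Hermitian solution is a harmonic metric for $(E,t\varphi)$. We call these \emph{Hermitian solutions}, and use the following known facts about them.

\begin{prop}\label{prop:known}
Let $s>0$.
\begin{itemize}
\item[(i)] \cite{Hit87,Sim88,Sim90} On $C$ a Hermitian solution exists if and only if $(E,\varphi)$ is polystable, and it is unique if $(E,\varphi)$ is stable. A stable parabolic Higgs bundle on $(C,D)$ has a unique Hermitian solution on $C\setminus D$ adapted to the parabolic structure.
\item[(ii)] \cite{Don}, \cite[\S2]{LM} On a relatively compact domain with smooth nonempty boundary there is a unique Hermitian solution, continuous up to the boundary, with given smooth boundary values.
\item[(iii)] \cite{Sim88}, \cite[\S2]{LM} A locally bounded family of Hermitian solutions, with $s$ in a compact subset of $(0,\infty)$, has locally bounded derivatives of every order.
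\item[(iv)] \cite[Lemma 3.1]{Sim88} If $h,h'$ are Hermitian solutions, then $\tr(h^{-1}h')$ is subharmonic. If it is constant, then $h^{-1}h'$ is holomorphic and commutes with $\varphi$.
\end{itemize}
\end{prop}

\subsection{Phases}
Write a matrix as $H=P+\I Q$, with $P=\re H$ and $Q$ Hermitian. It is \emph{accretive} if $P>0$. The accretive $n\times n$ matrices form an open convex cone $\cA$, which is preserved by inversion and by the congruences $H\mapsto T^\dagger HT$. The \emph{phases} $\theta_1\geq\dots\geq\theta_n$ of $H\in\cA$ are the eigenvalues of
\[
\Theta(H)=\arctan(P^{-1}Q),
\]
which is a smooth function of $H$. They lie in $(-\pi/2,\pi/2)$ and are invariant under congruence. Diagonalizing $P$ and $Q$ simultaneously shows that $H$ is congruent to
\begin{equation}\label{eq:normal}
\diag(\e^{\I\theta_1},\dots,\e^{\I\theta_n}).
\end{equation}
Put $\sigma_k(H)=\theta_1+\dots+\theta_k$ and $\sigma_0=0$. Thus $\sigma_n=\im\log\det$, for the branch on $\cA$ which is real on positive matrices. Let $H_{[k]}$ be the upper left $k\times k$ block of $H$. Cauchy interlacing for the pair $(Q,P)$ gives
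\begin{equation}\label{eq:interlace}
\im\log\det H_{[k]}\leq\sigma_k(H),
\end{equation}
with equality when $H$ has the form \eqref{eq:normal}. See \cite{FJ,WCKQ} for these notions, and \cite{GK} for the analogous convexity theorem on symmetric spaces.

Define
\[
\gamma(H)=\max_{0<k<n}\frac{2\sigma_k(H)}{k(n-k)},\qquad
\cU=\{H\in\cA:\ \det H=1,\ \sigma_n(H)=0,\ \gamma(H)<\pi/n\},
\]
and for $0\le\beta<\pi/n$ let $\cK_\beta=\{H\in\cU:\gamma(H)\leq\beta\}$. The condition $\gamma(H)\le\beta$ says that the phase vector lies in the convex hull of the permutations of $\frac\beta2(n-1,n-3,\dots,1-n)$. In particular it is unchanged if all phases change sign. A complex metric is \emph{admissible} if its normalized matrix lies in $\cU$ at every point.

The set $\cU$ is open and connected in $\SL(n,\C)$. The set $\cK_0$ consists of the positive matrices of determinant one, and is a totally real submanifold of $\cU$ of maximal dimension. For $H\in\cU$ we have
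\begin{equation}\label{eq:spread}
|\theta_j|\leq\tfrac12(n-1)\gamma(H)<\tfrac\pi2-\tfrac\pi{2n},
\end{equation}
so that $\pm Q\leq\cot(\pi/2n)P$. Since $\det H=1$, it follows that $\cK_\beta$ is closed in the space $M_n$ of all matrices, and that
\begin{equation}\label{eq:trace}
1\leq\|H\|\leq C_n\re\tr H,\qquad \det P\geq C_n^{-1}\qquad (H\in\cU).
\end{equation}
On positive matrices we use the distance $d(H,H')=\min\{c:\e^{-c}H'\leq H\leq\e^cH'\}$.

\subsection{Accretive functions and forms}
We record some classical function theory in the form in which we need it.

\begin{lem}\label{lem:herglotz}
Let $\Omega$ be a connected complex manifold, and consider holomorphic maps $F:\Omega\to M_m$ with $\re F\geq0$.
\begin{itemize}
\item[(i)] For $p_0\in\Omega$ and $K\subset\Omega$ compact, $\sup_K\|F\|\leq C\|F(p_0)\|$ with $C$ independent of $F$. A sequence of such maps which converges on a set of uniqueness converges locally uniformly.
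\item[(ii)] Let $\Omega=\{\re p>0\}\subset\C$, and suppose $F(p)$ is Hermitian for $p>0$. Then there is a finite positive matrix measure $\mu$ with
\[
F(p)=\int_0^1\frac{\de\mu(y)}{yp+(1-y)p^{-1}} .
\]
For each $p_0>0$ we have $F(p)=F(p_0)+\sum_{k\geq1}c_kw^k$, where $w=\frac{p-p_0}{p+p_0}$ and $-2F(p_0)\leq c_k\leq2F(p_0)$.
\end{itemize}
\end{lem}

\begin{proof}
For (i), apply Carath\'eodory's inequality to $v^\dagger Fv$ along a chain of discs, and then Vitali's theorem. For (ii), the Herglotz formula gives $F=\int\frac{\e^{\I\vartheta}+w}{\e^{\I\vartheta}-w}\,\de\mu(\vartheta)$ with $\mu$ of total mass $F(p_0)$. The reality assumption makes $\mu$ even in $\vartheta$, so $c_k=2\int\cos k\vartheta\,\de\mu$. When $p_0=1$, the even part of the kernel is $(yp+(1-y)p^{-1})^{-1}$ with $y=\sin^2(\vartheta/2)$.
\end{proof}

Next let $\Omega\subset\C^m$ be a product of plane domains, and $I\subset\Omega$ a product of compact real intervals of positive length. Apply the two-constants theorem in one variable at a time. For every compact $K\subset\Omega$ this gives a compact $K'\subset\Omega$ and $\omega>0$ such that
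\begin{equation}\label{eq:two}
\sup_K|u|\leq\bigl(\sup_I|u|\bigr)^\omega\bigl(\sup_{K'}|u|\bigr)^{1-\omega}\qquad\text{for all $u$ holomorphic on $\Omega$}.
\end{equation}

\begin{lem}\label{lem:smooth}
Let $U\subset\R^d$ be open, and let $F:U\times\Omega\to\C$ be locally bounded and holomorphic in the second variable. Suppose that for $p\in I$ the functions $F(\cdot,p)$ are smooth, with each derivative locally bounded uniformly in $p\in I$. Then $p\mapsto F(\cdot,p)$ is a holomorphic map from $\Omega$ to $C^\infty(U)$.
\end{lem}

\begin{proof}
The Taylor coefficients of $F$ at a point of $I$ are limits of difference quotients, so they are measurable on $U$. By re-expansion, so is every $F(\cdot,p)$. Let $\chi\in C_c^\infty(U)$. The Fourier transform of $\chi F(\cdot,p)$ at frequency $\xi$ is holomorphic in $p$, bounded on $K'$ uniformly in $\xi$, and $O(|\xi|^{-k})$ on $I$ for every $k$. By \eqref{eq:two} it decays rapidly, uniformly on $K$. Its inverse transform is therefore a holomorphic family of smooth functions. This family equals $\chi F$ at every point for $p\in I$, and hence for all $p$.
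\end{proof}

Finally, let $\cH$ be a Hilbert space, $\cN$ a closed subspace, and $b$ a bounded sesquilinear form with $\re b(u,u)\geq c\|u\|^2$ for some $c>0$. By the Lax--Milgram lemma, each $v\in\cH/\cN$ has a unique representative $u_v$ with $b(u_v,\cN)=0$. The \emph{quotient form}
\begin{equation}\label{eq:quotient}
b_\cN(v,v')=b(u_v,u'),\qquad u'\text{ any representative of }v',
\end{equation}
depends holomorphically on $b$. It is accretive, since $b_\cN(v,v)=b(u_v,u_v)$. If $b$ is Hermitian, then $b_\cN(v,v)$ is the minimum of $b(u,u)$ over the representatives of $v$.

\section{The building blocks}\label{sec:blocks}

We construct two holomorphic operations which preserve the sets $\cK_\beta$, one for each side of \eqref{eq:local}.

\subsection{A maximum principle for phases}

\begin{lem}\label{lem:support}
Let $H$ be a smooth $\cA$-valued function near $z=0$, with $H(0)$ of the form \eqref{eq:normal}. For each $k$ there is a smooth function $u_k\leq\sigma_k(H)$, with equality at $0$, such that
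\[
\del_z\del_\zbar u_k(0)=\im\sum_{j\leq k}R(H)_{jj}(0).
\]
In particular, if $R(H)=0$ on a domain, then each $\sigma_k(H)$ is subharmonic there.
\end{lem}

\begin{proof}
For invertible holomorphic $g_1,g_2$ we have
\begin{equation}\label{eq:covariance}
R(g_2^\dagger Hg_1)=g_1^{-1}R(H)g_1 .
\end{equation}
Let $g=1-z\,(H^{-1}\del_zH)(0)$ and $\widetilde H=g^\dagger Hg$. At the origin, $\del_z\widetilde H=0$ and $\del_z\del_\zbar\widetilde H=HR(H)$. Put $u_k=\im\log\det\widetilde H_{[k]}$. The inequality is \eqref{eq:interlace}, and at the origin
\[
\del_z\del_\zbar\log\det\widetilde H_{[k]}=\tr\bigl(H_{[k]}^{-1}(HR(H))_{[k]}\bigr)=\sum_{j\leq k}R(H)_{jj},
\]
because $H(0)$ is diagonal. If $R(H)=0$, the continuous function $\sigma_k(H)$ thus has at each point a smooth lower support function whose Laplacian vanishes at that point. Such a function is subharmonic.
\end{proof}

If $H,G\in\cA$, then $G+\lambda H$ is invertible for all $\lambda\geq0$. Hence the principal logarithm of $H^{-1}G$ is defined. It is traceless for $H,G\in\cU$, since $\cU$ is connected.

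\begin{lem}\label{lem:geodesic}
Let $H,G\in\cA$ with $H$ of the form \eqref{eq:normal}, and let $L=\log(H^{-1}G)$. Then $\im\sum_{j\leq k}L_{jj}\leq\sigma_k(G)-\sigma_k(H)$.
\end{lem}

\begin{proof}
The path $H(x)=H\e^{xL}$ from $H$ to $G$ stays in $\cA$, because for $0<x<1$
\[
H(x)=\frac{\sin\pi x}{\pi}\int_0^\infty(H^{-1}+\lambda G^{-1})^{-1}\lambda^{x-1}\,\de\lambda ,
\]
cf.\ \cite{Dru}. The function $H(\re z)$ has $R=0$, so $\sigma_k(H(x))$ is convex by Lemma \ref{lem:support}. Therefore
\[
\im\log\det H(x)_{[k]}\leq(1-x)\sigma_k(H)+x\sigma_k(G),
\]
with equality at $x=0$. Differentiate at $x=0$.
\end{proof}

\subsection{The curvature step}
Let $H:S^1\to\cA$ be continuous. On the Hardy space $\cH$ of $\C^n$-valued functions on the unit disc consider the form
\[
b(u,v)=\frac1{2\pi}\int_{S^1}v^\dagger Hu\,\de\vartheta.
\]
The \emph{Szeg\H o mean} $\sS(H)\in\cA$ is the matrix of its quotient form \eqref{eq:quotient} on $\cH/z\cH=\C^n$. The map $\sS$ is holomorphic for the supremum norm, and it is the identity on constants. If $g_1,g_2$ are holomorphic in the disc and continuous and invertible on its closure, they act as automorphisms of the pair $(\cH,z\cH)$. Hence, whenever both loops are accretive,
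\begin{equation}\label{eq:Scov}
\sS(g_2^\dagger Hg_1)=g_2(0)^\dagger\,\sS(H)\,g_1(0).
\end{equation}

\begin{prop}\label{prop:szego}
\begin{itemize}
\item[(i)] If $H$ takes values in $\cK_\beta$, then $\sS(H)\in\cK_\beta$.
\item[(ii)] For positive loops, $d(\sS(H),\sS(H'))$ is at most the mean of $d(H,H')$ over $S^1$.
\item[(iii)] If $H$ is smooth and $\cA$-valued near $0$, the Szeg\H o mean of its restriction to $|z|=\rho$ is $H(0)\exp\bigl(\rho^2R(H)(0)\bigr)+O(\rho^3)$. The error is locally uniform in the center of the circle.
\end{itemize}
\end{prop}

\begin{proof}
(i) It is enough to show, for every accretive loop, that $\log\det\sS(H)$ is the mean of $\log\det H$, and that $\sigma_k(\sS(H))$ is at most the mean of $\sigma_k(H)$. By uniform approximation we may assume $H$ smooth.

Take a Birkhoff factorization $H=g_2^\dagger\diag(z^{m_1},\dots,z^{m_n})g_1$, with $g_1,g_2$ as above \cite[Ch.~8]{PS}. The winding number $\sum m_j$ of $\det H$ is zero. If some $m_j<0$, then $u=g_1^{-1}e_j$ lies in $\cH$ while $Hu$ has only negative Fourier modes. This gives $b(u,u)=0$, which is impossible. Hence all $m_j$ vanish.

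Put $\widehat H=g_2^\dagger g_1$ on the whole disc. The function $u=g_1^{-1}g_1(0)v$ represents $v\in\C^n$ and satisfies $b(u,u')=u'(0)^\dagger\widehat H(0)v$ for all $u'\in\cH$. So $\sS(H)=\widehat H(0)$. Composing with M\"obius transformations, we see that every value of $\widehat H$ is a Szeg\H o mean, and hence is accretive. By \eqref{eq:covariance}, $R(\widehat H)=0$. Thus $\log\det\widehat H$ is harmonic, and $\sigma_k(\widehat H)$ is subharmonic by Lemma \ref{lem:support}. This proves both assertions.

(ii) On positive loops $\sS$ is monotone, by its description as a minimum. Suppose $H\leq\e^uH'$ with $u$ a real trigonometric polynomial of mean $u_0$. Write $\e^u=|g|^2$ with $g$ a nowhere vanishing holomorphic function. Then \eqref{eq:Scov} gives $\sS(H)\leq\e^{u_0}\sS(H')$. Approximate $d(H,H')$ from above by such $u$, and then exchange $H$ and $H'$.

(iii) Let $H_+(z)$ and $H_-(\zbar)$ be obtained from the second order Taylor polynomial of $H$ by setting $\zbar=0$ and $z=0$, respectively. Put $g_1=H_+^{-1}H(0)$ and $g_2^\dagger=H(0)H_-^{-1}$. Then $g_2^\dagger Hg_1$ has no terms in $z,\zbar,z^2,\zbar^2$. By \eqref{eq:covariance} it equals $H(0)\bigl(1+|z|^2R(H)(0)\bigr)+O(|z|^3)$. On $|z|=\rho$ this is constant up to $O(\rho^3)$. Now use \eqref{eq:Scov} and the local Lipschitz continuity of $\sS$.
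\end{proof}

\subsection{The Higgs step}
For the right side of \eqref{eq:local} we use an implicit Euler step. Given $G\in\cU$, $f\in M_n$ and $s\in\Sigma$, we seek $H\in\cU$ with
\begin{equation}\label{eq:resolvent}
\log(H^{-1}G)=s[f,H^{-1}f^\dagger H].
\end{equation}
This equation is invariant under changes of basis, acting on $G,H$ by congruence and on $f$ by conjugation. Write $\alpha=\arg s$ and $\theta_{jl}=\theta_j-\theta_l$. When $H$ has the form \eqref{eq:normal},
\begin{equation}\label{eq:higgs}
s[f,f^*]_{jj}=|s|\sum_l\Bigl(|f_{jl}|^2\e^{\I(\alpha+\theta_{jl})}-|f_{lj}|^2\e^{\I(\alpha-\theta_{jl})}\Bigr).
\end{equation}

\begin{prop}\label{prop:resolvent}
Equation \eqref{eq:resolvent} has a unique solution $H=\sJ(G,f,s)$ in $\cU$, and
\begin{equation}\label{eq:apriori}
\gamma(H)\leq\max\{\gamma(G),|\arg s|\}.
\end{equation}
The map $\sJ$ is continuous, and holomorphic in $(G,s)$. For $s>0$, the map $\sJ(\cdot,f,s)$ does not increase the distance $d$ on $\cK_0$.
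\end{prop}

\begin{proof}
Fix $f$. Let $B=\cU\times\Sigma$ and $B_\R=\cK_0\times(0,\infty)$. Let $Z\subset B\times\cU$ be the analytic set defined by \eqref{eq:resolvent}, with fibers $Z_b$.

\medskip
\noindent\textsc{Claim 1:} \emph{Every solution in $\cU$ satisfies \eqref{eq:apriori}.}

\noindent$\triangleright$ Put $H$ in the form \eqref{eq:normal}, and suppose that $\delta=\gamma(H)$ exceeds both $\gamma(G)$ and $|\alpha|$. Choose $0<k<n$ with $\sigma_k(H)=\delta k(n-k)/2$. Then
\[
\theta_k-\theta_{k+1}=2\sigma_k-\sigma_{k-1}-\sigma_{k+1}\geq\delta,\qquad\theta_1-\theta_n\leq(n-1)\delta .
\]
So for $j\leq k<l$ we have $0<\theta_{jl}\pm\alpha<n\delta<\pi$. This is where the angle $\pi/n$ enters. By \eqref{eq:higgs},
\[
\im\sum_{j\leq k}s[f,f^*]_{jj}=|s|\sum_{j\leq k<l}\bigl(|f_{jl}|^2\sin(\theta_{jl}+\alpha)+|f_{lj}|^2\sin(\theta_{jl}-\alpha)\bigr)\geq0 .
\]
But by \eqref{eq:resolvent} and Lemma \ref{lem:geodesic}, the left side is at most $\sigma_k(G)-\sigma_k(H)<0$. $\triangleleft$

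\medskip
\noindent\textsc{Claim 2:} \emph{Over $B_\R$ there is exactly one solution, and it does not increase $d$.}

\noindent$\triangleright$ By Claim 1, all solutions over $B_\R$ lie in $\cK_0$. There \eqref{eq:resolvent} is the Euler--Lagrange equation of the proper nonnegative function
\begin{equation}\label{eq:functional}
H\longmapsto\tfrac12\tr\bigl(\log(G^{-1}H)\bigr)^2+s\tr(ff^*),
\end{equation}
so a solution exists.

Let $(H,G)$ and $(H',G')$ be positive pairs solving \eqref{eq:resolvent}, with $G\leq cG'$. We show that $H\leq cH'$, which gives both remaining assertions. The equation is unchanged when $H'$ and $G'$ are multiplied by the same positive number. If the inequality fails, we can therefore arrange that $G<G'$ and $H\leq H'$, with $Hv=H'v=:v'$ for some $v\neq0$. Apply $v^\dagger H(\,\cdot\,)v$ to \eqref{eq:resolvent}. By the integral formula for the logarithm,
\[
\int_0^\infty\Bigl(\frac{v^\dagger v'}{1+\lambda}-v'^\dagger(G+\lambda H)^{-1}v'\Bigr)\de\lambda
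=s\bigl(v'^\dagger fH^{-1}f^\dagger v'-v^\dagger f^\dagger Hfv\bigr).
\]
The same identity holds for $(H',G')$. However, passing to $(H',G')$ strictly increases the left side and does not increase the right side. $\triangleleft$

\medskip
\noindent\textsc{Claim 3:} \emph{Each fiber $Z_b$ has at most one point.}

\noindent$\triangleright$ By Claim 1, $Z$ is closed in $B\times M_n$. By \eqref{eq:trace}, the map $\tr:Z_b\to\C$ is proper and its image lies in a half-plane. The image is analytic by Remmert's theorem, so it is discrete. The fibers of this map are compact analytic subsets of $M_n$, so they are finite. Hence $Z_b$ is discrete. Since \eqref{eq:resolvent} consists of $n^2-1$ equations in $n^2-1$ unknowns, each point of $Z$ has a neighborhood which is a finite branched cover of an open subset of $B$; see \cite{Chi}.

Define
\[
\Delta(b)=\sup_{H,H'\in Z_b}\frac{\|H-H'\|}{|\tr H|^2\,|\tr H'|^2},
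\]
with $\Delta(b)=0$ if $Z_b$ is empty. Fix $\eps>0$. By \eqref{eq:trace}, only $H,H'$ in a bounded set contribute more than $\eps$. Locally on $B$, the function $\max(\Delta,\eps)$ is therefore computed from finitely many branched covers. Its logarithm is continuous, and is plurisubharmonic away from the branch loci, hence everywhere. Letting $\eps\to0$, we find that $\log\Delta$ is plurisubharmonic or identically $-\infty$. By Claim 2 it equals $-\infty$ on $B_\R$. This set is totally real of maximal dimension, so it is not pluripolar. Thus $\Delta\equiv0$. $\triangleleft$

\medskip
It follows that $Z$ is the graph of a holomorphic map $H$ on an open set $B_0\supset B_\R$. Since $Z$ is closed, $|\tr H|\to\infty$ at every boundary point of $B_0$ in $B$. Extend $1/\tr H$ by zero to $B$. The extension is continuous, and holomorphic where it is nonzero, so it is holomorphic by Rad\'o's theorem. Its real part is nonnegative, and is positive on $B_0$. By the minimum principle it is positive everywhere. Hence $B_0=B$.

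Finally, let $f_j\to f$. At a point of $B_\R$ the minimizers of \eqref{eq:functional} stay bounded, so they converge by uniqueness. By Lemma \ref{lem:herglotz}(i), $\sJ(\cdot,f_j,\cdot)\to\sJ(\cdot,f,\cdot)$ locally uniformly on $B$. This proves continuity.
\end{proof}

\section{Approximate solutions}\label{sec:approx}

In this section $X$ is noncompact. Then $E$ is holomorphically trivial, and there is a holomorphic immersion $z:X\to\C$ \cite{GN}. So \eqref{eq:local} is a global form of the equation.

Suppose that $H^\circ$ is an admissible solution for some $s_0\in\Sigma$, with $\gamma_0=\sup_X\gamma(H^\circ)<\pi/n$. For existence we only need the case where $s_0=1$ and $H^\circ$ is Hermitian. The general case will give uniqueness. Put
\[
G_\zeta=H^\circ\exp\bigl((\zeta-\I)\Theta(H^\circ)\bigr).
\]
In a basis where $H^\circ$ has the form \eqref{eq:normal}, $G_\zeta=\diag(\e^{\zeta\theta_j})$. Thus $G_\I=H^\circ$, the matrix $G_\zeta$ is positive for real $\zeta$, and its phases are the numbers $\theta_j\im\zeta$. We use the parameters
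\[
p=(s,\zeta)\in\Omega=\Sigma\times\{\zeta:\gamma_0|\im\zeta|<\pi/n\},\qquad
\beta_p=\max\{|\arg s|,\gamma_0|\im\zeta|\},
\]
and set $p_0=(s_0,\I)$ and $\Omega_\R=(0,\infty)\times\R$.

Let $Y\Subset X$ be a domain with smooth boundary. For $p\in\Omega_\R$ let $H_p$ be the Hermitian solution on $Y$ with coupling $s$ and boundary values $G_\zeta$.

\begin{prop}\label{prop:dirichlet}
For each $x\in Y$, the function $p\mapsto H_p(x)$ extends holomorphically to $\Omega$. The extension satisfies $H_p(x)\in\cK_{\beta_p}$ and $H_{p_0}(x)=H^\circ(x)$.
\end{prop}

The proof occupies the rest of this section.

\subsection{The iteration}
Let $\chi:Y\to[0,1]$ be continuous with compact support. Let $r>0$ be small enough that the $z$-discs of radius $r$ about the points of $\supp\chi$ lie in a fixed compact subset of $Y$. Put $\rho=r\chi$, and let $S_x$ be the circle of radius $\rho(x)$ about $x$. For continuous $G:\overline Y\to\cU$ define
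\[
\Phi_s(G)(x)=\sJ\bigl(\sS(G|_{S_x}),\ \rho(x)f(x),\ s\bigr).
\]
Where $\rho=0$ this is just $G(x)$. The approximate solutions are
\[
H^j_p=\Phi_s^j(G_\zeta),\qquad j=0,1,2,\dots
\]
By Propositions \ref{prop:szego} and \ref{prop:resolvent}, they are jointly continuous in $(x,p)$, holomorphic in $p$, and take values in $\cK_{\beta_p}$.

Let $H$ be a smooth admissible solution with coupling $s$. By \eqref{eq:local} and uniqueness in Proposition \ref{prop:resolvent}, $\sJ(H\e^{\rho^2R(H)},\rho f,s)=H$ for small $\rho$. The Cauchy estimates show that $\sJ$ is locally Lipschitz in its first argument. So Proposition \ref{prop:szego}(iii) gives
\begin{equation}\label{eq:consistent}
\Phi_s(H)=H+O(\rho^3).
\end{equation}

Let $\sP u(x)$ denote the mean of a function $u$ over $S_x$, and put $A=\max_{\overline Y}|z|^2$. Since $\sP|z|^2=|z|^2+\rho^2$, a telescoping sum gives
\begin{equation}\label{eq:green}
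\sum_{j\geq0}\sP^j\rho^2\leq A .
\end{equation}

\subsection{Error estimates}

\begin{lem}\label{lem:real}
Fix $x\in Y$, a finite set $F\subset\Omega_\R$ and $\eps>0$. There is a choice of $\chi$ such that the following hold for all sufficiently small $r$.
\begin{itemize}
\item[(i)] $\sup_Yd(H^j_p,H_p)\leq\sup_Yd(G_\zeta,H_p)+\eps$ for all $j$ and all $p\in F$.
\item[(ii)] There is $j\leq r^{-5/2}$ such that $d(H_p^j(x),H_p(x))\leq3\eps$ for all $p\in F$.
\end{itemize}
\end{lem}

\begin{proof}
Let $e_j=d(H^j_p,H_p)$. The function $e_0$ is continuous and vanishes on $\del Y$. Choose $\chi$ equal to $1$ wherever $e_0\geq\eps$ for some $p\in F$. Then $e_0\leq\eps+Mr^{-2}\rho^2$, with $M$ independent of $r$. The distance estimates for $\sS$ and $\sJ$, together with \eqref{eq:consistent}, give $e_{j+1}\leq\sP e_j+Cr\rho^2$, with $C$ independent of $r$ and $j$. By \eqref{eq:green},
\[
e_j\leq\sP^je_0+CAr\leq\eps+Mr^{-2}\sP^j\rho^2+CAr .
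\]
The first inequality gives (i). By \eqref{eq:green} again, there is $j\leq r^{-5/2}$ with $\sP^j\rho^2(x)\leq Ar^{5/2}$. For this $j$ we have $e_j(x)\leq\eps+MAr^{1/2}+CAr$, which gives (ii).
\end{proof}

\begin{lem}\label{lem:complex}
Suppose in addition that $(1,0)\in F$ and $\eps\leq1$. For small $r$ and all $j$ we have $\sup_Y\|H^j_{p_0}-H^\circ\|\leq C'jr^3$, with $C'$ independent of $F,\eps,\chi,r$ and $j$.
\end{lem}

\begin{proof}
Since $H^\circ$ is smooth near $\overline Y$, \eqref{eq:consistent} gives $\Phi_{s_0}(H^\circ)=H^\circ\exp(r^3\xi)$, where $\xi$ is continuous, traceless, and bounded independently of all choices. Fix a connected open set $\Omega'\Subset\Omega$ containing $(1,0)$ and $p_0$. There is a fixed $\tau_0>0$ such that $G_\zeta\e^{\tau\xi}$ takes values in $\cU$ for $p\in\Omega'$ and $|\tau|<\tau_0$. For $x'\in Y$ and $i\geq0$, consider
\[
(p,\tau)\longmapsto\Phi_s^i(G_\zeta\e^{\tau\xi})(x') .
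\]
These maps are holomorphic and accretive. By Lemma \ref{lem:real}(i) they are uniformly bounded at $p=(1,0)$, $\tau=0$. By Lemma \ref{lem:herglotz}(i) and the Cauchy estimates, they are uniformly Lipschitz near $(p_0,0)$. Comparing $\tau=r^3$ with $\tau=0$ gives $\|H^{i+1}_{p_0}-H^i_{p_0}\|\leq C'r^3$. Sum over $i<j$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:dirichlet}]
Exhaust a countable dense subset of $\Omega_\R$ by finite sets $F_m\ni(1,0)$. Apply Lemma \ref{lem:real} with $F=F_m$, $\eps=1/m$ and radii $r_m\to0$, and let $j_m$ be given by part (ii). The holomorphic accretive functions $p\mapsto H_p^{j_m}(x)$ converge to $H_p(x)$ on the dense subset. By Lemma \ref{lem:herglotz}(i) they converge on $\Omega$ to a holomorphic function with values in $\cK_{\beta_p}$. Since $j_mr_m^3\to0$, Lemma \ref{lem:complex} shows that its value at $p_0$ is $H^\circ(x)$. By the identity theorem, adding one more point to the dense subset does not change the limit. So the limit equals $H_p(x)$ on all of $\Omega_\R$.
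\end{proof}

\section{Passing to exact solutions}\label{sec:exact}

\subsection{Noncompact surfaces}
No assumption is made here on the behavior of $(E,\varphi)$ at infinity.

\begin{thm}\label{thm:open}
Let $X$ be noncompact, and let $H^\circ$ and $\Omega$ be as in \S\ref{sec:approx}. There is a family $H_p$, $p=(s,\zeta)\in\Omega$, of solutions of \eqref{eq:local} on $X$, holomorphic in $p$ with values in $C^\infty$, such that
\[
H_{p_0}=H^\circ,\qquad H_p\in\cK_{\beta_p}.
\]
Moreover $C^{-1}\re H^\circ\leq\re H_p\leq C\re H^\circ$ on $X$, with $C$ locally bounded in $p$. If $H^\circ$ is Hermitian, the family is independent of $\zeta$.
\end{thm}

\begin{proof}
Apply Proposition \ref{prop:dirichlet} to an exhaustion $Y_1\Subset Y_2\Subset\cdots$ of $X$, obtaining functions $H^{(m)}_p$. At a given point choose a basis in which $H^\circ$ has the form \eqref{eq:normal}. Lemma \ref{lem:herglotz}(i) bounds $\|H^{(m)}_p\|$ in this basis, independently of the point and of $m$. With \eqref{eq:spread} and \eqref{eq:trace}, this gives the stated two-sided bound for each $H_p^{(m)}$.

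By Proposition \ref{prop:known}(iii), a subsequence converges smoothly on compact sets for all $p$ in a countable dense subset of $\Omega_\R$. By Lemma \ref{lem:herglotz}(i) it then converges at every point of $X$ for every $p\in\Omega$. The limit $H_p$ is holomorphic in $p$ and satisfies the same bounds. For real $p$ it is a Hermitian solution with locally uniform derivative bounds, again by Proposition \ref{prop:known}(iii). Lemma \ref{lem:smooth} now shows that $H_p$ is a holomorphic family of smooth maps. Equation \eqref{eq:local} holds on $\Omega_\R$, and hence on $\Omega$. If $H^\circ$ is Hermitian, then $G_\zeta=H^\circ$ for all $\zeta$, which gives the last assertion.
\end{proof}

\subsection{The Hitchin--Simpson theorem for complex coupling}

\begin{thm}\label{thm:main}
Let $(E,\varphi)$ be a Higgs bundle of rank $n$ on a compact Riemann surface $C$.
\begin{itemize}
\item[(i)] For each $s\in\Sigma$, equation \eqref{eq:hitchin} has an admissible solution if and only if $(E,\varphi)$ is polystable.
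\item[(ii)] If $(E,\varphi)$ is stable, the admissible solution $h_s$ is unique. It depends holomorphically on $s\in\Sigma$, is the harmonic metric for $s>0$, and satisfies $\gamma(h_s)\leq|\arg s|$.
\end{itemize}
For a stable parabolic Higgs bundle on $(C,D)$, weakly or strongly parabolic, the adapted harmonic metrics likewise extend to a holomorphic family $h_s$, $s\in\Sigma$, of admissible solutions on $C\setminus D$ with $\gamma(h_s)\leq|\arg s|$. The metrics $\re h_s$ are mutually bounded, locally uniformly in $s$.
\end{thm}

\begin{proof}
In the parabolic case, apply Theorem \ref{thm:open} to $h_1$ on $C\setminus D$. For $s>0$ the resulting Hermitian solution is mutually bounded with $h_1$. It is therefore adapted, and Proposition \ref{prop:known}(i) identifies it.

Now let $D$ be empty, and put $X=C\setminus\{x_0\}$. Call a Hermitian solution on $X$ \emph{bounded} if it is mutually bounded with a smooth metric on $C$. Suppose that $(E,\varphi)$ is stable, that $s>0$, and that $h'$ is a bounded solution. A bounded subharmonic function on $X$ is constant. By Proposition \ref{prop:known}(iv), $h_s^{-1}h'$ is then a bounded holomorphic endomorphism commuting with $\varphi$. It extends over $x_0$ and is scalar by stability. Since the determinants agree, $h'=h_s$.

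Consequently Theorem \ref{thm:open}, applied to $h_1$, continues the harmonic metrics to $\Sigma$ over $X$. The continuations for two choices of $x_0$ agree by the identity theorem, so we obtain a family on $C$. Let $h^\circ$ be any admissible solution with coupling $s_0$. By compactness $\sup\gamma(h^\circ)<\pi/n$, so Theorem \ref{thm:open} applies to it. The resulting family equals $h_s$ on $\Omega_\R$, and therefore on $\Omega$. At $p_0$ this gives $h^\circ=h_{s_0}$, and (ii) is proved.

If $(E,\varphi)$ is polystable, choose a harmonic metric for which its stable summands, of ranks $n_i$, are orthogonal. Continue each summand with its determinant fixed. The direct sum solves \eqref{eq:hitchin}. It is admissible because $\sum k_i(n_i-k_i)\leq k(n-k)$ whenever $0\le k_i\le n_i$ and $\sum k_i=k$.

Conversely, suppose that an admissible solution exists. Theorem \ref{thm:open} at $p=(1,0)$ gives a bounded Hermitian solution on $X$. Let $V\subset E$ be a $\varphi$-invariant subbundle of rank $k$, with orthogonal projection $\Pi$. By the Chern--Weil formula, the induced metric on $L=(\Det V)^n\otimes(\Det E)^{-k}$ has curvature a negative multiple of $|\delbar\Pi|^2+|[\varphi,\Pi]|^2$. The logarithm of the norm of a local holomorphic frame is thus bounded and subharmonic, and it extends subharmonically across $x_0$. Hence $\deg L\leq0$. If equality holds, then $\Pi$ is holomorphic and commutes with $\varphi$. Being bounded, it extends to $C$ and splits off $V$. So $(E,\varphi)$ is polystable.
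\end{proof}

\begin{rem}
Suppose that $(E,\varphi)$ is stable and that the metric on $\Det E$ is flat. Then
\[
\delbar_E+\del^{h_{ab}}+a\,\varphi+b\,\varphi^{*_{h_{ab}}},\qquad(a,b)\in\C^2,\quad ab\in\Sigma,
\]
is a holomorphic family of flat connections. It contains both the twistor line of $(E,\varphi)$, where $ab=1$, and the image of its $\C^\times$-orbit under the non-abelian Hodge correspondence, where $b=\bar a$.
\end{rem}

\subsection{Convergent expansions}
The map $s\mapsto s^{n/2}=t^n$ takes $\Sigma$ onto the right half-plane. So Lemma \ref{lem:herglotz}(ii) gives the following.

\begin{cor}
For a stable, possibly parabolic, Higgs bundle and each point $x$ outside $D$, there is a positive measure $\mu_x$ on $[0,1]$, with values in Hermitian forms on $E_x$, such that
\[
h_{t^2}(x)=\int_0^1\frac{\de\mu_x(y)}{y\,t^n+(1-y)\,t^{-n}},\qquad|\arg t|<\frac\pi{2n}.
\]
\end{cor}

Now let $E$ be a stable bundle on $C$, with Narasimhan--Seshadri metric $h_0$ \cite{NS}, and let $\varphi$ be any Higgs field. Write $h=h_0\e^u$ with $u$ a section of $\End_0E$. Equation \eqref{eq:hitchin} is holomorphic in $(u,s)$, and its linearization at $(0,0)$ is the invertible operator $\delbar\del^{h_0}$. The implicit function theorem gives $a>0$ and an accretive solution, holomorphic on $|s|<a$. Each of its Taylor coefficients is obtained from the preceding ones by inverting this one linear operator.

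\begin{cor}\label{cor:NS}
Re-expand this solution in the variable
\[
w=\frac{(1+s/a)^n-1}{(1+s/a)^n+1},\qquad\text{so that}\qquad h_s=h_0+\sum_{k\geq1}c_kw^k .
\]
Then $-2h_0\leq c_k\leq2h_0$ for all $k$. For every $t\geq0$ the series converges uniformly on $C$ to the harmonic metric of $(E,t\varphi)$.
\end{cor}

\begin{proof}
If $H$ solves \eqref{eq:local} with coupling $s$, then $H^\dagger$ solves it with coupling $\bar s$. So the local solution is Hermitian for real $s$, and it agrees with the family of Theorem \ref{thm:main} on $\Sigma\cap\{|s|<a\}$. Together they define an accretive holomorphic function on $\Sigma\cup\{|s|<a\}$.

This set contains the sector $|\arg(s+a)|<\pi/2n$. Indeed, suppose $|s|\geq a$. In the triangle with vertices $-a,0,s$, the angle at $s$ is at most the angle at $-a$. Hence $|\arg s|\leq2|\arg(s+a)|$. Now apply Lemma \ref{lem:herglotz}(ii) with $p=(1+s/a)^n$ and $p_0=1$.
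\end{proof}

\section{Geometry of \texorpdfstring{$\cM$}{M} along rays}\label{sec:geometry}

Let $\cM$ be the moduli space of stable $\SL(n,\C)$-Higgs bundles on $C$, or of stable parabolic ones with fixed weights and residue eigenvalues. Let a tangent vector $v$ be represented by a square integrable deformation $(\dot\eta,\dot\varphi)$ of $(\delbar_E,\varphi)$. The Hitchin metric at radius $t>0$ is the Hermitian form
\begin{equation}\label{eq:gt}
g_t(v,v)=\inf_{\dot\nu}\int_{C\setminus D}|\dot\eta-\delbar_E\dot\nu|^2_{h_s}+t^2\,|\dot\varphi+[\dot\nu,\varphi]|^2_{h_s},
\end{equation}
where $\dot\nu$ ranges over smooth sections of $\End_0E$ with compact support in $C\setminus D$. Up to a constant factor this is the metric $g_{L^2,t}$ of \cite[\S7]{FMSW}: the minimizer is the Coulomb gauge representative, with the Friedrichs condition at $D$. When $\C^\times$ acts on $\cM$, $g_t$ is the pullback of $g_1$ by $\varphi\mapsto t\varphi$. The energy along the ray is
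\[
\cE(t)=t^2\int_{C\setminus D}|\varphi|^2_{h_s}.
\]
It is finite if $D$ is empty, and also in the strongly parabolic case.

\begin{thm}\label{thm:metric}
Put $N=2n-1$. At every point of $\cM$, the form $g_t$ extends holomorphically to $|\arg t|<\pi/2N$, and $t^{-1}g_t$ has positive real part there. Consequently:
\begin{itemize}
\item[(i)] There is a positive measure $\Gamma$ on $[0,1]$, with values in Hermitian forms on the tangent space, such that
\[
g_t=\int_0^1\frac{\de\Gamma(y)}{y\,t^{2n-2}+(1-y)\,t^{-2n}} .
\]
\item[(ii)] Fix $t_0>0$. Put $w=(t^N-t_0^N)/(t^N+t_0^N)$, and let $c_k$ be the Taylor coefficients of $(t_0/t)g_t$ at $w=0$. For all $t>0$, $m\geq0$ and $v$,
\[
\Bigl|\frac{t_0}{t}\,g_t(v,v)-\sum_{k=0}^mc_k(v,v)\,w^k\Bigr|\leq\frac{2|w|^{m+1}}{1-|w|}\,g_{t_0}(v,v).
\]
\end{itemize}
If $D$ is empty, $g_t$ extends holomorphically to the full sector $|\arg t|<\pi/2n$.
\end{thm}

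\begin{thm}\label{thm:energy}
If $\cE(1)<\infty$, there is a finite positive measure $\kappa$ on $[0,1]$ such that
\begin{equation}\label{eq:energy}
\cE=\int_0^1\frac{\lambda\,\de\kappa(y)}{y\lambda+1-y},\qquad\lambda=t^{2n}.
\end{equation}
In other words, $\cE$ is a complete Bernstein function of $\lambda$. In particular $(-1)^{k+1}\del_\lambda^k\cE\geq0$ for all $k\geq1$ and $\lambda>0$.
\end{thm}

Both proofs use the form $\langle u,u'\rangle_H=\tr(uH^{-1}u'^\dagger H)$ on endomorphisms. It is holomorphic in $H$, and it is the usual inner product when $H>0$. When $H$ has the form \eqref{eq:normal},
\begin{equation}\label{eq:endform}
\langle u,u\rangle_H=\sum_{j,l}|u_{jl}|^2\e^{\I\theta_{jl}} .
\end{equation}

\subsection{Proof of Theorem \ref{thm:energy}}
By Theorem \ref{thm:main}, the integral $\cE=s\int\langle\varphi,\varphi\rangle_{h_s}$ converges and is holomorphic on $\Sigma$. The map $\lambda=s^n$ takes $\Sigma$ onto $\C\setminus(-\infty,0]$. A holomorphic function on this slit plane has the form \eqref{eq:energy} if it is nonnegative on $(0,\infty)$ and satisfies $\im\lambda\cdot\im\cE\geq0$ \cite[Theorem 6.2]{SSV}. So we must show that $\alpha\im\cE\geq0$, where $\alpha=\arg s$.

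Consider the bounded smooth function $\Psi=\frac12\tr\Theta(h_s)^2$. Fix a point $x$, let $\theta_j$ be the phases at $x$, and choose a frame in which $h_s(x)$ has the form \eqref{eq:normal}. Convexity of the square and summation by parts give
\[
\Psi(x')+\Psi(x)\geq\sum_j\theta_j\,\theta_j(x')=\sum_{k<n}(\theta_k-\theta_{k+1})\,\sigma_k(h_s(x'))\geq\sum_{k<n}(\theta_k-\theta_{k+1})\,u_k(x').
\]
Here $u_k$ is given by Lemma \ref{lem:support}, and equality holds at $x'=x$. Comparing Laplacians at $x$, and using \eqref{eq:local} and \eqref{eq:higgs}, we obtain
\[
\del_z\del_\zbar\Psi\geq\sum_j\theta_j\im\bigl(s[f,f^*]_{jj}\bigr)=|s|\sum_{j,l}|f_{jl}|^2\,\theta_{jl}\sin(\alpha+\theta_{jl}).
\]
Together with \eqref{eq:endform}, this gives
\begin{equation}\label{eq:pick}
\del_z\del_\zbar\Psi+\alpha\im\bigl(s\langle f,f\rangle_{h_s}\bigr)\geq|s|\sum_{j,l}|f_{jl}|^2(\alpha+\theta_{jl})\sin(\alpha+\theta_{jl})\geq0,
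\end{equation}
since $|\alpha+\theta_{jl}|\leq n|\alpha|<\pi$ by \eqref{eq:spread}.

If $D$ is empty, integrate \eqref{eq:pick} over $C$. Otherwise integrate it against a cutoff function which, near each puncture, is a fixed function of $L^{-1}\log|z|$. The Laplacian of this cutoff has $L^1$ norm $O(L^{-1})$. Since $\Psi$ is bounded, its contribution vanishes as $L\to\infty$. In both cases $\alpha\im\cE\geq0$. \qed

\subsection{Proof of Theorem \ref{thm:metric}}
Let $\cH$ be the Hilbert space of pairs $(\dot\eta,\dot\varphi)$ which are square integrable for $h_1$. Let $\cN$ be the closure of the space of pairs $(-\delbar_E\dot\nu,[\dot\nu,\varphi])$. Neither space depends on $t$. Consider the sesquilinear form whose values on the diagonal are
\[
b_t=\int_{C\setminus D}t^{-1}\langle\dot\eta,\dot\eta\rangle_{h_s}+t\,\langle\dot\varphi,\dot\varphi\rangle_{h_s}.
\]
By the uniform bounds in Theorem \ref{thm:main}, this is a holomorphic family of bounded forms on $\cH$. By \eqref{eq:spread}, $|\theta_{jl}|\leq(n-1)|\arg s|=2(n-1)|\arg t|$. So when the integrand is expanded as in \eqref{eq:endform}, each term has argument at most $N|\arg t|$ in absolute value. Hence $\re b_t$ is coercive for $|\arg t|<\pi/2N$.

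The quotient form \eqref{eq:quotient} of $b_t$ is therefore holomorphic and accretive in this sector. For $t>0$ it equals $t^{-1}g_t$ on the tangent space, by \eqref{eq:gt}. Statements (i) and (ii) are now Lemma \ref{lem:herglotz}(ii) with $p=t^N$.

Finally suppose that $D$ is empty. The generator of the $\R^+$-action on $\cM$ is the $g_1$-gradient of $\frac12\cE(1)$ \cite{Hit87}. Since this vector field is holomorphic,
\begin{equation}\label{eq:flow}
t\,\del_tg_t=2\,\del\delbar\,\cE(t)\qquad(t>0),
\end{equation}
where $\del\delbar$ denotes the complex Hessian on $\cM$. By \eqref{eq:energy}, $\cE$ is locally bounded on $\cM\times\{|\arg t|<\pi/2n\}$, and it is smooth for real $t$. By Lemma \ref{lem:smooth}, the right side of \eqref{eq:flow} extends holomorphically to this sector. Integrating in $t$ extends $g_t$. \qed

\section{Two examples}\label{sec:examples}

\subsection{Cyclic Higgs bundles and optimality}
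Let $C$ have genus at least two, and let $0\neq q\in H^0(C,K_C^n)$. Put $E=\bigoplus_{j=1}^nK_C^{(n+1-2j)/2}$. Let $\varphi_q$ have entries $1$ on the subdiagonal, $q$ in the upper right corner, and zero elsewhere. These Higgs bundles are stable \cite{Hit92}, and $(E,t\varphi_q)\cong(E,\varphi_{t^nq})$ for $t\in\C^\times$.

\begin{prop}\label{prop:sharp}
Let $s_*\neq0$ be a boundary point of $\Sigma$. For a suitable multiple of $q$, none of $h_s$, $\cE$ and $g_t$ at $(E,\varphi_q)$ extends holomorphically across $s_*$. Moreover, the exponent $N$ in Theorem \ref{thm:metric} cannot be decreased.
\end{prop}

\begin{proof}
Rewrite \eqref{eq:energy} as
\[
\cE=\cE_0+b\lambda+\int_{(0,\infty)}\frac{\lambda}{\lambda+\tau}\,\de\kappa'(\tau).
\]
By Stieltjes inversion, $\kappa'$ vanishes near $\tau$ if $\cE$ continues across $\lambda=-\tau$ with real values on the real axis.

The energy of $(E,\varphi_{cq})$ is real analytic in $c\in\C$, by the implicit function theorem, and depends only on $|c|$. So $\cE$ is a convergent power series in $\lambda=|c|^2$ near $0$, and $\kappa'$ vanishes near $0$. On the other hand, $\cE$ is comparable to $t^2=\lambda^{1/n}$ for large $t$. The lower bound comes from the eigenvalues of $\varphi_q$, and the upper bound is Simpson's main estimate \cite[Proposition 2.1]{Moc16}. Hence $\kappa'\neq0$.

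Let $\tau_0=\min\supp\kappa'>0$. Suppose that $\cE$ continued from either half-plane to a disc about $-\tau_0$. The continuation would be real on half of the real diameter, and hence on all of it. This contradicts $\tau_0\in\supp\kappa'$. So $\cE$ is singular at $s=\tau_0^{1/n}\e^{\pm\I\pi/n}$, and rescaling $q$ moves one of these points to $s_*$.

A continuation of $h_s$ would continue $\cE$, since $\det H=1$. So would a continuation of $g_t$, since $t\del_t\cE=2g_t(V,V)$ for the generator $V$ of the $\R^+$-action. Finally, the tangent vector $v$ to the line $c\mapsto(E,\varphi_{cq})$ at $c=0$ has weight $n$. Thus $t^{-1}g_t(v,v)=t^Ng_1(v,v)$, whose real part vanishes at $|\arg t|=\pi/2N$.
\end{proof}

\begin{rem}
This example suggests that for a general complex simple group the optimal sector is given by the Coxeter number in place of $n$. We have not proved this.
\end{rem}

\subsection{Rank two parabolic Higgs bundles}
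For $n=2$ and a point with smooth spectral curve, it is proved in \cite[\S7]{FMSW} that $g_t-g_{\mathrm{sf},t}=O(\e^{-\eps t})$, where the semiflat metric $g_{\mathrm{sf},t}$ is a polynomial in $t$. This estimate persists for complex radius.

\begin{cor}
At such a point, $g_t-g_{\mathrm{sf},t}$ decays exponentially in $|t|$ in every closed subsector of $|\arg t|<\pi/6$.
\end{cor}

\begin{proof}
Apply \eqref{eq:two}, with $I=[1,2]$, to the entries of $\tau\mapsto g_{T\tau}-g_{\mathrm{sf},T\tau}$. They are $O(\e^{-\eps T})$ on $I$. By Theorem \ref{thm:metric}(i) they are $O(T^4)$ on compact subsets of the sector.
\end{proof}

On the four-punctured sphere with nilpotent residues, \cite[\S8]{FMSW} describes the ALG metric through two radial coordinates. One is the coordinate $r$ on the Hitchin base, which is proportional to $t^2$ along a ray. The other is the moment map $\hat r$ of the circle action, an increasing affine function of $\cE$. Their difference is estimated there as $r\to\infty$. Theorem \ref{thm:energy} gives a relation valid all the way in to the nilpotent cone: along each ray, $\hat r$ is, up to an additive constant, a complete Bernstein function of $r^2$.

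\end{document}
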